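\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\W{{\mathcal W}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}

\title{On Smoluchowski's coagulation equation with a homogeneous kernel:
failure of the scaling hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Smoluchowski's coagulation equation with a kernel homogeneous of degree $\gamma<1$. The scaling hypothesis asserts that its solutions of finite mass become self-similar at large times. For every $\gamma<1$ we find an open set of kernels such that:
1) the mass of a solution with nearly monodisperse data stays for all time near a geometric progression of sizes with ratio $2$;
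2) such a solution has no limit under any rescaling of sizes;
3) there is a solution of finite mass which is discretely self-similar but not self-similar.
This set contains strictly positive real-analytic kernels, which for $\gamma=0$ lie between two positive constants. Classical kernels, such as the constant and the Brownian ones, become counterexamples after a change on a bounded range of size ratios. The progression corresponds to the zeros of a Mellin symbol, as in Minlos's theory of three particles with point interaction.
\end{abstract}

\section{Introduction and main results}

This paper is devoted to the large-time behaviour of the solutions of Smoluchowski's equation
\begin{equation}
\partial_t f(x)=\frac12\int_0^x K(y,x-y)f(y)f(x-y)\,dy-f(x)\int_0^\infty K(x,y)f(y)\,dy .
\end{equation}
Here $f$ is the concentration of particles of size $x>0$, and $K(x,y)$ is the rate at which two particles merge. We work with the mass distribution $\mu_t=xf(t,x)\,dx$, normalized to be a probability measure, and with the weak form
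\begin{equation}\label{weak}
\frac d{dt}\int g\,d\mu_t=\iint\frac{K(x,y)}{y}\,\big(g(x+y)-g(x)\big)\,\mu_t(dx)\,\mu_t(dy),
\end{equation}
which also covers discrete sizes. The kernel is continuous, non-negative, symmetric and homogeneous of degree $\gamma<1$:
\begin{equation}\label{kernel}
K(x,y)=y^\gamma k(u),\qquad u=\log_2\frac yx,\qquad x\leqslant y .
\end{equation}
We put $\rho=1-\gamma$, fix $\lambda\in(0,\rho)$, and assume that the norm
\begin{equation}
\|k\|=\sup_{u\geqslant0}2^{-\lambda u}|k(u)|
\end{equation}
is finite. For a suitable $\lambda$ this is true whenever
\begin{equation}\label{class}
K(x,y)\leqslant Cx^{\gamma-b}y^{b}\quad(x\leqslant y)\quad\text{with some } b<1 .
\end{equation}

We call $\mu_0$ \emph{regular} if it has a finite first moment and is supported in some interval $[\xi,\infty)$, $\xi>0$. On this interval $K\leqslant C(x+y)$. Hence, by \cite[Theorem 2.1]{Nor}, equation \eqref{weak} has a unique global solution consisting of probability measures on $[\xi,\infty)$. Its first moment is locally bounded in time, and \eqref{weak} holds for all bounded Borel $g$.

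Denote by $S_r\mu$ the image of $\mu$ under $x\mapsto rx$. The \emph{scaling hypothesis} \cite{FW,DE} asserts that $S_{1/\ell(t)}\mu_t$ converges, for a suitable $\ell(t)$, to a universal profile. The expected order of $\ell(t)$ is
\begin{equation}
s(t)=(1+\rho t)^{1/\rho}.
\end{equation}
This is the central conjecture in the theory of the equation; see the surveys \cite{Ald,Ley}. It is proved for the constant kernel \cite{MP} and for its small bounded perturbations of degree zero \cite{CT}. Self-similar profiles are known to exist for wide families of kernels \cite{FL,EMR}.

The closest results in the opposite direction concern kernels concentrated at the diagonal. For the singular kernel $x^{1+\gamma}\delta(x-y)$, different progressions $\{2^jx\}$ do not interact, and solutions oscillate \cite{LNV}. Formal and numerical evidence of instability for kernels of degree one concentrated near the diagonal is given in \cite{HNV}. Stable peaks in a coagulation--fragmentation equation with a kernel supported near the diagonal are constructed in \cite{BNV}. Log-periodic stationary solutions, fed by a source of mass at the origin, are found in \cite{FLNV}. For a strictly positive kernel no progression is invariant, since the sizes $1$ and $2$ produce the size $3$. We know of no earlier counterexample to the hypothesis with such a kernel.

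Geometric progressions also appear in the work of Minlos \cite{Min} on the Ter-Martirosian--Skornyakov operator. There the Mellin transform turns the homogeneous part of the operator into a shift across a strip and a multiplication by a symbol. A pair of zeros of the symbol on the middle line produces a geometric progression of eigenvalues. Its ratio is fixed by the zeros, its position is a free parameter on a circle, and it survives the addition of the remaining part of the operator.

A similar structure is present in \eqref{weak}. Put
\begin{equation}
\M_t(z)=\int x^z\,\mu_t(dx),\qquad \omega=\frac{2\pi}{\ln2}.
\end{equation}
Collisions of equal particles act on $\M_t$ through a shift by $\rho$ and the symbol $2^z-1$, whose zeros $i\omega\Z$ lie on the line of mass conservation. The difficulty here is that these zeros give only neutral modes, while the remaining collisions act for an infinite time. We overcome it with a Lyapunov functional whose main part is a finite combination of the values of $\M_t$ at the zeros.

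\begin{theor}\label{main}
Let $\gamma<1$ and $0<\lambda<\rho$. There is a bounded function $k_0\geqslant0$ such that for every $\eta\in(0,1/2)$ one can find $\eps>0$ with the following property. Let $k\geqslant0$ be continuous, $\|k-k_0\|\leqslant\eps$, and let
\begin{equation}\label{data}
\operatorname{supp}\mu_0\subset[1,\infty),\qquad \int x\,d\mu_0\leqslant2,\qquad |\M_0(i\omega)|\geqslant1-\eps .
\end{equation}
Then:
\begin{itemize}
\item[{\rm1.}] the family $S_{1/s(t)}\mu_t$ is tight in $(0,\infty)$, and for all $t\geqslant0$
\begin{equation}\label{sync}
|\M_t(i\omega)|\geqslant1-\eta,\qquad
\Big|\frac d{dt}\arg\M_t(i\omega)\Big|\leqslant\frac{\eta}{1+\rho t};
\end{equation}
\item[{\rm2.}] there is no function $\ell(t)>0$ for which $S_{1/\ell(t)}\mu_t$ converges vaguely, as $t\to\infty$, to a non-zero measure on $(0,\infty)$; moreover, the orders $p$ for which the rescaled moment $s(t)^{-p}\M_t(p)$ has a limit form a discrete subset of $(-\rho,1)$;
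\item[{\rm3.}] there exist $Q>1$ and a solution $\tilde\mu_t$, $t>0$, of mass one (with test functions $g\in C^1_c(0,\infty)$) which is not self-similar and satisfies
\begin{equation}\label{dss}
\tilde\mu_{Q^\rho t}=S_Q\tilde\mu_t,\qquad t>0 .
\end{equation}
\end{itemize}
\end{theor}

Conditions \eqref{data} hold for the monodisperse datum $\delta_1$. They also hold for all data, smooth or not, supported in a short interval $[1,1+\eps']$.

\begin{corol}\label{cor}
For such data the scaling hypothesis fails for the following kernels:
\begin{itemize}
\item[{\rm1.}] $K=(x+y)^\gamma P\big(xy/(x+y)^2\big)$, where $\gamma<1$ is arbitrary and $P$ is a suitable polynomial, positive on $[0,1/4]$;
\item[{\rm2.}] $K=K_*+B$, where $K_*$ is any kernel satisfying \eqref{kernel} and \eqref{class}, and $B\geqslant0$ is a suitable smooth kernel of the same degree which vanishes outside a compact range of ratios $x/y$.
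\end{itemize}
\end{corol}

\begin{rem}
For $\gamma=0$ the kernels in item 1 are rational functions bounded between two positive constants. Thus the smallness assumption in \cite{CT} cannot be dropped. In item 2 one may take the Brownian kernel $K_*=(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3})$. So the behaviour of $K$ as $x/y\to0$, on which the classification in \cite{DE} rests, does not decide whether scaling holds.
\end{rem}

\begin{rem}
Put $x_0(t)=\exp(\omega^{-1}\arg\M_t(i\omega))$. The first inequality in \eqref{sync} means that $2\int\sin^2(\pi\log_2(x/x_0))\,d\mu_t\leqslant\eta$, so the mass lies near the progression $\{2^jx_0(t)\}$. By the second one, $x_0(t)$ moves much more slowly than the typical size $s(t)$.
\end{rem}

\section{Preliminary facts and first steps of the proof of Theorem \ref{main}}

\noindent{\bf 1.}
We pass to the variables $\tau=\ln s(t)$, $\nu_\tau=S_{1/s(t)}\mu_t$. For a function $G$ put
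\[
\Delta G(x,y)=G(x+y)-G(x)-G(y).
\]
With a probability measure $\nu$ we associate the measure $\Pi=\Pi_\nu$ on the pairs $x\leqslant y$ given by
\begin{equation}
\int\Phi\,d\Pi=\frac12\iint\Phi(x\wedge y,\,x\vee y)\,(x\vee y)^{-\rho}\,\nu(dx)\,\nu(dy).
\end{equation}
In integrals against $\Pi$ we always have $u=\log_2(y/x)$.

Let $g(\tau,x)$ be a $C^1$ function with $g$, $\partial_\tau g$, $x\partial_xg$ bounded, and let $G=xg$. Since $d\tau/dt=s^{-\rho}$, symmetrization of \eqref{weak} gives
\begin{equation}\label{resc}
\frac d{d\tau}\int g\,d\nu_\tau=\int(\partial_\tau g-x\partial_xg)\,d\nu_\tau+\int k(u)\,\frac{\Delta G(x,y)}{x}\,d\Pi_{\nu_\tau}.
\end{equation}
Note that
\begin{equation}\label{lip}
|\Delta G(x,y)|\leqslant2x\sup|\partial_xG| .
\end{equation}

\medskip\noindent{\bf 2.}
Take $g=x^z$ with $\Re z=0$. Then $\Delta G/x=y^zN(z,u)$, where
\[
N(z,u)=\frac{(1+r)^{1+z}-1-r^{1+z}}{r},\qquad r=2^{-u}.
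\]
In particular $N(z,0)=2(2^z-1)$. For $Z=Z(\nu)=\int x^{i\omega}d\nu$ we obtain
\begin{equation}\label{mellin}
\frac{dZ}{d\tau}+i\omega Z=\int k(u)\,N(i\omega,u)\,y^{i\omega}\,d\Pi,\qquad N(i\omega,0)=0 .
\end{equation}
We call $\nu$ a \emph{lattice measure} if it is carried by a single progression $\{2^{j+\vartheta},\ j\in\Z\}$. This is equivalent to $|Z(\nu)|=1$.

\medskip\noindent{\bf 3.}
Denote by $X$ the set of probability measures on $(0,\infty)$ such that
\begin{equation}\label{X}
\nu((0,\xi])\leqslant C_0\xi^\rho\quad(\xi>0),\qquad\int x\,d\nu\leqslant C_1 .
\end{equation}
It is convex and compact in the weak topology.

\begin{lem}\label{apriori}
The constants $C_0\geqslant1$ and $C_1\geqslant2$ can be chosen, depending only on $\gamma$ and $\lambda$, so that the following holds. Suppose that $k\geqslant1/2$ on $[0,1/7]$ and that, for some $A,R>0$,
\begin{equation}\label{kbound}
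k(u)\leqslant2^{1+\lambda u}+A\,\mathbf 1_{\{2^u\geqslant R\}},\qquad 8C_0AR^{-\rho}\leqslant1 .
\end{equation}
If $\mu_0\in X$ is regular, then $\nu_\tau\in X$ for all $\tau\geqslant0$, and
\begin{equation}\label{slack}
\int x\,d\nu_\tau\leqslant\tfrac12C_1(1+e^{-\tau/2}).
\end{equation}
\end{lem}

The proof is given in the Appendix. From now on $C_0$ and $C_1$ are fixed. Data satisfying \eqref{data} belong to $X$.

\medskip\noindent{\bf 4.}
By a \emph{trajectory} we mean a continuous map $\tau\mapsto\nu_\tau\in X$ satisfying \eqref{resc}.

\begin{prop}\label{compact}
Let $\Phi$ be continuous and $|\Phi|\leqslant2^{\lambda u}$. Then $\int\Phi\,d\Pi_\nu$ is continuous on $X$ and bounded by a constant independent of $\Phi$. If $\|k_j-k\|\to0$, then every sequence of trajectories for the kernels $k_j$ on $[0,T]$ has a subsequence converging uniformly to a trajectory for $k$.
\end{prop}

\noindent{\bf Proof.}
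Summing \eqref{X} over the intervals $(2^{-j-1}y,2^{-j}y]$, we get for $\nu\in X$ and $0<\lambda'<\rho$
\begin{equation}\label{dyadic}
\int_{x\leqslant y}(y/x)^{\lambda'}\,\nu(dx)\leqslant C(\lambda')\,y^\rho .
\end{equation}
This gives the bound. Now take $\lambda'>\lambda$ and use the tightness of $X$. We see that the pairs with $u$ large, or with $y$ outside a large compact set, contribute uniformly little. Continuity follows.

By \eqref{resc} and \eqref{lip}, the integrals of a test function along the trajectories are uniformly Lipschitz in $\tau$. The Arzel\`a--Ascoli theorem gives a convergent subsequence. The continuity just proved allows us to pass to the limit in the integrated form of \eqref{resc}. \qed

\section{The kernel $k_0$ and its Lyapunov functional}

The kernel has two parts. The first merges particles of nearly equal size and so averages their positions relative to the progression. The second lets large particles absorb much smaller ones lying off the progression.

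\medskip\noindent{\bf 1.}
Put $a=1/100$. Fix smooth functions $h,\chi,q$ with values in $[0,1]$ such that:
\begin{itemize}
\item $h=1$ on $[0,15a]$ and $h=0$ on $[16a,\infty)$;
\item $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$;
\item $q$ has period $1$, $q=0$ on $[-a,9a]$ and $q=1$ on $[10a,1-2a]$.
\end{itemize}
We define
\begin{equation}\label{k0}
k_0(u)=h(u)+Ak_1(u),\qquad k_1(u)=\chi(u-\log_2R)\,q(u),
\end{equation}
where $A\geqslant1$ and $R\geqslant2000$ will be chosen in Lemma \ref{lyap}. Note that $k_0(j)=0$ for $j=1,2,\dots$

The asymmetry of $q$ matters. Absorption can only increase the size of the larger particle. It is therefore allowed more readily when this particle lags behind the progression defined by the smaller one.

\medskip\noindent{\bf 2.}
Given $\vartheta\in\R$, we call $\theta(x)=\log_2x-\vartheta\pmod 1$ the \emph{phase} of $x$, and we represent it in $[-1/2,1/2]$. Fix a smooth function $\sigma:\R/\Z\to[0,1]$ whose zero set is exactly $[-11a,3a]$ and which equals $1$ outside $(-12a,4a)$. Put
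\[
v(\theta)=\sin^{2n}\pi\theta,\qquad\psi(x)=\frac{x^{\rho/2}}{1+x^{\rho/2}},
\]
\begin{equation}
V(x)=x\,v(\theta(x)),\qquad U(x)=x\,\sigma(\theta(x))\,\psi(x),\qquad W=V+\kappa U .
\end{equation}
The function $V(x)/x$ is a finite combination of the powers $x^{ij\omega}$, $j\in\Z$, so that $V(2x)=2V(x)$. The derivatives of $V$ and $U$ are bounded uniformly in $\vartheta$.

\begin{lem}\label{pairs}
One can choose an integer $n\geqslant2$ and constants $\kappa,c,C>0$, independent of $\vartheta$, $A$ and $R$, with the following property. Let $x\leqslant y$ have phases $\alpha$ and $\beta$. If $u\leqslant16a$, then
\begin{equation}\label{near}
\frac{\Delta W(x,y)}{x}\leqslant-c\,u^{2n}+C\big(\sigma(\alpha)v(\beta)+\sigma(\beta)v(\alpha)\big).
\end{equation}
If $y\geqslant2000\,x$ and $q(u)\neq0$, then
\begin{equation}\label{far}
\frac{\Delta W(x,y)}{x}\leqslant-c+C\sigma(\beta).
\end{equation}
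\end{lem}

This lemma is proved in the Appendix.

\medskip\noindent{\bf 3.}
We introduce two continuous functions on $X\times\R/\Z$:
\begin{align}
\W(\nu,\vartheta)&=\int\big(v(\theta(x))+\kappa\,\sigma(\theta(x))\psi(x)\big)\,d\nu,\\
\D(\nu,\vartheta)&=\int\sigma(\theta(x))\,x\psi'(x)\,d\nu+\int\big(h(u)u^{2n}+k_1(u)\big)\,d\Pi_\nu .
\end{align}
Along a trajectory we evaluate them at $(\nu_\tau,\vartheta-\tau/\ln2)$. In the original variables this means that the progression is kept at rest.

\begin{lem}\label{lyap}
One can choose $A$, $R$ with $8C_0AR^{-\rho}\leqslant1$, and constants $\delta_0,c_*,C_*>0$, so that along every trajectory and for every $\vartheta$
\begin{equation}\label{decay}
\frac{d\W}{d\tau}\leqslant-c_*\D+C_*\|k-k_0\|\qquad\text{whenever }\ \W\leqslant\delta_0 .
\end{equation}
\end{lem}

\noindent{\bf Proof.}
In this proof $c,c',C$ denote positive constants independent of $A$ and $R$, and $\sigma$ stands for $\sigma(\theta(x))$.

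Apply \eqref{resc} with $G=W$. The operator $\partial_\tau-x\partial_x$ annihilates the moving phase. By \eqref{lip} and Proposition \ref{compact}, the difference $k-k_0$ contributes at most $C\|k-k_0\|$. Lemma \ref{pairs} then gives
\begin{equation}\label{first}
\begin{split}
\frac{d\W}{d\tau}\leqslant{}&-\kappa\int\sigma\,x\psi'\,d\nu-c\int h\,u^{2n}\,d\Pi-cA\int k_1\,d\Pi\\
&+CI_1+CAI_2+C\|k-k_0\|,
\end{split}
\end{equation}
where
\[
I_1=\int h(u)\big(\sigma(\alpha)v(\beta)+\sigma(\beta)v(\alpha)\big)\,d\Pi,\qquad
I_2=\int k_1(u)\,\sigma(\beta)\,d\Pi .
\]
In $I_1$ the partners of a particle $x$ lie in $[x/2,2x]$, and the integral of $v$ over them is at most $\min(C_0(2x)^\rho,\W)$. In $I_2$ the partners of $y$ have total mass at most $\min(C_0(y/R)^\rho,1)$. Therefore
\begin{equation}\label{errors}
I_1\leqslant C\int\sigma\min(1,\W x^{-\rho})\,d\nu,\qquad
I_2\leqslant C\int\sigma\min(R^{-\rho},x^{-\rho})\,d\nu .
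\end{equation}

Next we bound the absorption from below. Put $\xi_0=(4C_0)^{-1/\rho}$ and $\xi_1=4C_1$. By \eqref{X}, $\nu([\xi_0,\xi_1])\geqslant1/2$. If $\W\leqslant v(a)/4$, then the points $y\in[\xi_0,\xi_1]$ with phase $|\beta|\leqslant a$ carry mass at least $1/4$.

Let $y$ be such a point, and let $x\leqslant x_R:=\xi_0/(2R)$ have a phase $\alpha$ with $\sigma(\alpha)>0$. Modulo $1$ we have $\alpha\in(3a,1-11a)$, so $u=\beta-\alpha\in(10a,1-2a)$. Hence $k_1(u)=1$, and
\begin{equation}\label{absorb}
\int k_1\,d\Pi\geqslant\frac14\,\xi_1^{-\rho}\int_{x\leqslant x_R}\sigma\,d\nu .
\end{equation}

We use half of the first and third terms of \eqref{first} to compensate $CI_1+CAI_2$. By \eqref{errors} and \eqref{absorb}, it suffices to have, for all $x>0$,
\begin{equation}\label{goal}
C\min(1,\W x^{-\rho})+CA\min(R^{-\rho},x^{-\rho})\leqslant c'A\,\mathbf 1_{\{x\leqslant x_R\}}+\frac\kappa2\,x\psi'(x).
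\end{equation}
Fix $A=\max(1,2C/c')$. Then \eqref{goal} holds for $x\leqslant x_R$ as soon as $AR^{-\rho}\leqslant1$.

For $x>x_R$ we have
\[
x\psi'(x)\geqslant\frac\rho8\min(x^{\rho/2},x^{-\rho/2})\geqslant c\,R^{\rho/2}\min(R^{-\rho},x^{-\rho}).
\]
If $\W\leqslant R^{-2\rho}$, then also $\W x^{-\rho}\leqslant C\min(R^{-\rho},x^{-\rho})$ for these $x$. So \eqref{goal} holds for $x>x_R$ when $R$ is large enough. We fix such an $R$, with $8C_0AR^{-\rho}\leqslant1$, and put $\delta_0=\min(R^{-2\rho},v(a)/4)$. \qed

\medskip
The kernel $k_0$ is now fixed. Every $k\geqslant0$ close enough to it satisfies the assumptions of Lemma \ref{apriori}.

\begin{lem}\label{rigid}
If $k=k_0$ and $\D=0$ along a trajectory on $[0,1]$, then $\nu_0$ is a lattice measure.
\end{lem}

The proof is given in the Appendix.

\section{End of the proof of Theorem \ref{main}}

Put $\E(\nu)=\min_\vartheta\W(\nu,\vartheta)$. This function is continuous on $X$ and vanishes exactly on the lattice measures.

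\begin{prop}\label{trap}
For each $\delta\in(0,\delta_0/2]$ there are $\eps,d>0$ with the following property. If $\|k-k_0\|\leqslant\eps$, then every trajectory with $\E(\nu_0)\leqslant\delta_0/2$ satisfies
\begin{equation}\label{step}
\sup_{0\leqslant\tau\leqslant1}\E(\nu_\tau)\leqslant\E(\nu_0)+\delta,\qquad
\E(\nu_1)\leqslant\max\big(\delta,\ \E(\nu_0)-d\big).
\end{equation}
\end{prop}

\noindent{\bf Proof.}
Choose $\vartheta$ with $\W(\nu_0,\vartheta)=\E(\nu_0)$, and let $C_*\eps\leqslant\delta/2$. By \eqref{decay} and continuity, $\W\leqslant\E(\nu_0)+\delta/2<\delta_0$ on $[0,1]$. This proves the first inequality, and also the second one when $\E(\nu_0)\leqslant\delta/2$.

There is $d>0$ such that, for all small $\eps$, the condition $\E(\nu_0)\geqslant\delta/2$ implies $c_*\int_0^1\D\,d\tau\geqslant2d$. Indeed, otherwise Proposition \ref{compact} would give a trajectory for $k_0$ with $\D\equiv0$ and $\E(\nu_0)\geqslant\delta/2$, contrary to Lemma \ref{rigid}. It remains to take $C_*\eps\leqslant d$ and to integrate \eqref{decay}. \qed

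\medskip\noindent{\bf The proof of assertion 1.}
For a lattice measure, $\Pi$ is carried by the integer values of $u$. If $k=k_0$, the right side of \eqref{mellin} then vanishes, because $N(i\omega,0)=0$ and $k_0(j)=0$ for $j\geqslant1$. By Proposition \ref{compact} and the compactness of $X$, there is $\delta_1\leqslant\delta_0/2$ such that the conditions $\E\leqslant2\delta_1$ and $\|k-k_0\|\leqslant\delta_1$ imply
\begin{equation}\label{rot}
|Z|\geqslant1-\eta,\qquad\Big|\frac1Z\frac{dZ}{d\tau}+i\omega\Big|\leqslant\eta .
\end{equation}
Again by compactness, we can choose first $\eta_1\in(0,1/2)$ and then $\delta_2\in(0,\delta_1]$ so that on $X$
\[
|Z|\geqslant1-\eta_1\ \Rightarrow\ \E\leqslant\delta_1,\qquad
\E\leqslant2\delta_2\ \Rightarrow\ |Z|\geqslant1-\eta_1/2 .
\]
Take $\eps$ and $d$ from Proposition \ref{trap} with $\delta=\delta_2$. Decrease $\eps$ so that $\eps\leqslant\min(\delta_1,\eta_1)$ and Lemma \ref{apriori} applies.

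Let $\mu_0\in X$ be regular, with $|Z(\mu_0)|\geqslant1-\eta_1$. By Lemma \ref{apriori} the rescaled solution is a trajectory. Iterating \eqref{step}, we find that $\E(\nu_\tau)\leqslant2\delta_1$ for all $\tau$, and that $\E(\nu_\tau)\leqslant2\delta_2$ for $\tau\geqslant T_0:=1+\delta_1/d$. Thus \eqref{rot} holds for all $\tau\geqslant0$, and
\begin{equation}\label{late}
|Z(\nu_\tau)|\geqslant1-\eta_1/2,\qquad\tau\geqslant T_0 .
\end{equation}
Since $\M_t(i\omega)=e^{i\omega\tau}Z(\nu_\tau)$ and $d\tau/dt=(1+\rho t)^{-1}$, the inequalities \eqref{rot} give \eqref{sync}. Tightness follows from $\nu_\tau\in X$.

\medskip\noindent{\bf The proof of assertion 2.}
By \eqref{rot},
\begin{equation}\label{wind}
|Z(\nu_\tau)|\geqslant\tfrac12,\qquad\arg Z(\nu_\tau)\to-\infty\quad(\tau\to\infty),
\end{equation}
where $\arg$ is a continuous branch.

Suppose that $S_{1/\ell(t)}\mu_t$ converges vaguely to a non-zero measure. Since $X$ is tight, $\ell(t)/s(t)$ stays between two positive constants for large $t$. Hence the convergence is weak and the limit is a probability measure.

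For a probability measure $\nu$ define $L(\nu)$ by $\int x(x+L)^{-1}d\nu=1/2$. The function $L$ is weakly continuous, and $L(S_r\nu)=rL(\nu)$. So the measures $S_{1/L(\nu_\tau)}\nu_\tau$ also converge weakly. Therefore the continuous function $L(\nu_\tau)^{-i\omega}Z(\nu_\tau)$ has a non-zero limit, and its argument is bounded. But $\ln L$ is bounded on $X$, which contradicts \eqref{wind}.

By \eqref{X}, the functions $z\mapsto\int x^z\,d\nu_\tau=s^{-z}\M_t(z)$ are analytic in the strip $-\rho<\Re z<1$ and locally bounded there, uniformly in $\tau$. Suppose they converge on a set with an accumulation point in the strip. By Vitali's theorem they then converge at $z=i\omega$, which again contradicts \eqref{wind}.

\medskip\noindent{\bf The proof of assertion 3.}
We apply a fixed point argument, as is done for stationary profiles in \cite{FL,EMR}, to a return map. For $0<\xi<1$ put
\[
Y_\xi=\{\nu\in X:\ \operatorname{supp}\nu\subset[\xi,\infty),\ \Re Z(\nu)\geqslant1-\eta_1\}.
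\]
This set is convex and compact, and it contains the Dirac mass at $1$. Its elements are regular. By Proposition \ref{compact} and the uniqueness of solutions, the trajectory depends continuously on its initial point in $Y_\xi$.

Along such a trajectory, $\arg Z$ starts in $(-\pi/2,\pi/2)$ and decreases at a rate between $\omega-1$ and $\omega+1$. Fix a large integer $j_0$, and let $T(\nu_0)$ be the time at which $\arg Z=-2\pi j_0$. The function $T$ is continuous, and $T_0\leqslant T\leqslant T_1$ with $T_1$ independent of $\xi$. By \eqref{late}, $Z(\nu_T)$ is real and at least $1-\eta_1/2$.

Let $J_\xi\nu$ be the image of $\nu$ under $x\mapsto\max(x,\xi)$. This operation preserves the first condition in \eqref{X}. It moves a mass of at most $C_0\xi^\rho$, and it increases the first moment by at most $\xi$. In view of \eqref{slack}, for small $\xi$ the continuous map
\[
\nu_0\mapsto J_\xi\,\nu_{T(\nu_0)}
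\]
sends $Y_\xi$ into itself. By the Schauder--Tychonoff theorem it has a fixed point.

Now let $\xi\to0$. Proposition \ref{compact} yields a trajectory and a time $T\in[T_0,T_1]$ with $\nu_T=\nu_0$. This trajectory satisfies \eqref{rot}. Extend it periodically to $\tau\in\R$ and put
\[
\tilde\mu_t=S_{e^\tau}\nu_\tau,\qquad e^{\rho\tau}=\rho t,\qquad Q=e^T .
\]
Then $\tilde\mu_t$ solves \eqref{weak} and satisfies \eqref{dss}. The proof of assertion 2 applies to it, so it is not self-similar. This completes the proof of Theorem \ref{main}.

\medskip\noindent{\bf The proof of Corollary \ref{cor}.}
In item 2 choose $\lambda>b-\gamma$, so that $K_*$ has finite norm. Since $k_0$ is bounded and $\lambda>0$, cutting $k_0$ off at a large value of $u$ changes it by less than $\eps/3$ in norm. The resulting kernel can be written as $(x+y)^\gamma\Phi\big(xy/(x+y)^2\big)$, where $\Phi\geqslant0$ is continuous on $[0,1/4]$ and vanishes near $0$.

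Uniform approximation of $\Phi$ by a positive polynomial gives item 1. Approximation by a smooth non-negative function vanishing near $0$ gives a smooth kernel $B_0$ within $2\eps/3$ of $k_0$. Theorem \ref{main} applies to $B_0+K_*/\Lambda$ for large $\Lambda$. Multiplying a kernel by $\Lambda$ only changes the unit of time, so we may take $B=\Lambda B_0$. \qed

\appendix
\section*{Appendix}
\refstepcounter{section}

\subsection{The proof of Lemma \ref{apriori}}

The first bound in \eqref{X} is an analogue of Oleinik's estimate for conservation laws. Put $F(t,\xi)=\mu_t((0,\xi])$, and divide $(\xi/2,\xi]$ into seven intervals of ratio $2^{1/7}$. If $x$ and $y$ lie in the same interval, then $x+y>\xi$ and $K(x,y)/y\geqslant\xi^{-\rho}/2$. Equation \eqref{weak} with $g=\mathbf 1_{(0,\xi]}$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{ole}
\partial_tF(t,\xi)\leqslant-\frac1{14}\,\xi^{-\rho}\big(F(t,\xi)-F(t,\xi/2)\big)^2 .
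\end{equation}
Put
\[
C_0=1+\frac{14\rho}{(1-2^{-\rho})^2},\qquad\bar F(t,\xi)=\frac{C_0\xi^\rho}{1+\rho t}.
\]
We must show that $F\leqslant\bar F$. This is true at $t=0$, and it is true for all $t$ when $\xi$ lies below the support of $\mu_0$.

Suppose it is true for all $t$ at $\xi/2$. At any time when $F(t,\xi)\geqslant\bar F(t,\xi)$, inequality \eqref{ole} gives
\[
\partial_tF\leqslant-\frac1{14}(1-2^{-\rho})^2\xi^{-\rho}\bar F^2\leqslant-\frac\rho{C_0}\,\xi^{-\rho}\bar F^2=\partial_t\bar F .
\]
Hence $F\leqslant\bar F$ at $\xi$ for all $t$. The first bound in \eqref{X} follows by induction.

Now put $m=\int x\,d\nu_\tau$. Taking $g=\min(x,j)$ in \eqref{weak} and letting $j\to\infty$, we get
\[
m'=-m+\iint K\,d\nu_\tau\,d\nu_\tau .
\]
The bound already proved gives, as in \eqref{dyadic}, $\int_{x\leqslant y}x^{-\lambda}d\nu_\tau\leqslant C\min(y^{\rho-\lambda},1)$. Together with \eqref{kbound} this yields
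\[
\iint K\,d\nu_\tau\,d\nu_\tau\leqslant C\int\min(y,y^{\gamma+\lambda})\,d\nu_\tau+2C_0AR^{-\rho}m\leqslant C'+\frac m4+\frac m4 .
\]
Here we used $\gamma+\lambda<1$, and $C'$ depends only on $\gamma$ and $\lambda$. With $C_1=\max(2,4C')$ we obtain $m'\leqslant-m/2+C_1/4$, which implies \eqref{slack}. \qed

\subsection{The proof of Lemma \ref{pairs}}

Differentiation gives
\begin{align}
V'(x)&=\sin^{2n-1}\pi\theta\,\Big(\sin\pi\theta+\frac{2n\pi}{\ln2}\cos\pi\theta\Big),\label{V1}\\
xV''(x)&=\frac{2n\pi\sin^{2n-2}\pi\theta}{(\ln2)^2}\Big(\pi(2n-1)\cos^2\pi\theta-\pi\sin^2\pi\theta+\ln2\,\sin\pi\theta\cos\pi\theta\Big).\notag
\end{align}
For $n\geqslant2$ it follows that $|V'|\leqslant10n\,|\sin\pi\theta|^{2n-1}$ and
\begin{equation}\label{convex}
xV''(x)\geqslant c\,\theta^{2n-2},\qquad|\theta|\leqslant20a .
\end{equation}
The ratio $\sin\pi r/\sin\pi(r+a/2)$ is bounded on $[0,5a]$ by a constant less than $1$. We can therefore fix $n$ so large that
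\begin{equation}\label{choice}
10n\sin^{2n-1}\pi r\leqslant\tfrac12\,v(r+a/2),\qquad0\leqslant r\leqslant5a .
\end{equation}

\medskip\noindent{\bf The proof of \eqref{far}.}
If $\beta\notin[-12a,4a]$, then $\sigma(\beta)=1$, and \eqref{far} follows from \eqref{lip}. For the remaining $\beta$ we use
\[
\Delta V=\int_y^{x+y}V'(\xi)\,d\xi-x\,v(\alpha).
\]
Since $y\geqslant2000\,x$, the phase $\theta$ of $\xi$ stays in $[\beta,\beta+a/8]$. There are two cases.

\begin{itemize}
\item[1)] $\beta\in[-12a,-a/4]$. Then $\theta\in[-12a,-a/8]$, and $V'\leqslant-c$ by \eqref{V1}. Hence $\Delta V\leqslant-cx$.

\item[2)] $\beta\in[-a/4,4a]$. The condition $q(\beta-\alpha)\neq0$ excludes $\alpha\in[\beta-9a,\beta+a]$. Since $9a-\beta\geqslant\beta+a$, we get $|\alpha|\geqslant\beta+a$. On the other hand, $|\theta|\leqslant\beta+a/2\leqslant5a$. Thus $|\alpha|\geqslant|\theta|+a/2$, and \eqref{choice} gives $|V'|\leqslant v(\alpha)/2$. Hence $\Delta V\leqslant-x\,v(\alpha)/2\leqslant-x\,v(a/2)/2$.
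\end{itemize}
In both cases $|\Delta U|\leqslant Cx$ by \eqref{lip}. So \eqref{far} holds for all small $\kappa$.

\medskip\noindent{\bf The proof of \eqref{near}.}
Suppose first that one of $|\alpha|,|\beta|$ exceeds $20a$. Then $\sigma=1$ at this phase, and the other phase has modulus at least $4a$. The bracket in \eqref{near} is at least $v(4a)$, and \eqref{near} follows from \eqref{lip}.

Now let $|\alpha|,|\beta|\leqslant20a$. Then $\beta-\alpha=u$, and the phase runs from $\alpha$ to $\beta$ on $[x,y]$. Put $\bar x=(x+y)/2$. Since $V(2\bar x)=2V(\bar x)$, we obtain from \eqref{convex}
\begin{equation}\label{second}
\Delta V=-\int_x^y\min(\xi-x,y-\xi)\,V''(\xi)\,d\xi\leqslant-c\,x\,u^2\max(|\alpha|,|\beta|)^{2n-2}.
\end{equation}
For the last inequality it is enough to integrate over the quarter of the phase interval adjacent to the end with the larger modulus. There $|\theta|\geqslant\max(|\alpha|,|\beta|)/2$.

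If $\alpha,\beta\in[-11a,3a]$, then $\Delta U=0$. Since $\max(|\alpha|,|\beta|)\geqslant u/2$, inequality \eqref{second} implies \eqref{near}.

Otherwise $\max(|\alpha|,|\beta|)\geqslant3a$, and \eqref{second} gives $\Delta V\leqslant-c\,xu^2$. The phase of $x+y$ lies in $[\alpha,\beta]$, and $\sigma$ has a bounded second derivative. Therefore
\[
\Delta U\leqslant U(x+y)\leqslant Cx\big(\sigma(\alpha)+\sigma(\beta)+u^2\big).
\]
If $\sigma(\alpha)>0$, then $|\alpha|\geqslant3a$, so that either $|\beta|\geqslant a$ or $u\geqslant2a$. Consequently
\[
\sigma(\alpha)\leqslant C\big(\sigma(\alpha)v(\beta)+u^2\big),
\]
and the same holds with $\alpha$ and $\beta$ interchanged. For small $\kappa$ the terms $\kappa Cxu^2$ are absorbed by $\Delta V$. As $u^2\geqslant u^{2n}$, we obtain \eqref{near}. \qed

\subsection{The proof of Lemma \ref{rigid}}

We return to the original variables $\mu_t$, in which $\vartheta$ is constant. The vanishing of the first term of $\D$ means that $\mu_t$ is carried by the intervals
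\[
\big[2^{j+\vartheta-11a},\ 2^{j+\vartheta+3a}\big],\qquad j\in\Z .
\]
Two points of one such interval have $u\leqslant14a$, and $h=1$ on $[0,15a]$. Since $\int h\,u^{2n}d\Pi=0$, each interval contains at most one point of the support of $\mu_t$.

Thus $\mu_t$ is atomic. As $\int k_1\,d\Pi=0$ too, the measure $k_0\,d\Pi$ is carried by the diagonal. Writing $m_x(t)=\mu_t(\{x\})$, we find that the equation reduces to
\[
\frac d{dt}\int g\,d\mu_t=\sum_xx^{-\rho}m_x^2\,\big(g(2x)-g(x)\big),\qquad g\in C_c^1(0,\infty).
\]
Integrate in time and let $g$ decrease to the indicator function of a point. This gives, for every $x>0$,
\[
m_x'=(x/2)^{-\rho}m_{x/2}^2-x^{-\rho}m_x^2\geqslant(x/2)^{-\rho}m_{x/2}^2-x^{-\rho}m_x .
\]
By induction, if $x$ is an atom of $\mu_0$, then all the points $2^jx$, $j\geqslant0$, are atoms of $\mu_t$ for $t>0$. Two atoms of $\mu_0$ with different phases would therefore produce two atoms in the same interval, which is impossible. Hence $\nu_0=\mu_0$ is a lattice measure. \qed

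\section*{Concluding remarks}

{\bf 1.}
The failure of scaling is not caused by the absence of a profile. Repeat the fixed point argument of Section 4 with a fixed return time $T$ and without the condition on $Z$. Letting $\xi\to0$ and then $T\to0$, we obtain a stationary trajectory, that is, a self-similar solution of mass one. It does not attract the data \eqref{data}. We do not know whether it is unique.

\medskip\noindent{\bf 2.}
The solution in assertion 3 generates the family of solutions $S_r\tilde\mu_{r^{-\rho}t}$, which is periodic in $\ln r$. Its parameter on the circle plays the role of the parameter of the selfadjoint extensions in \cite{Min}.

\medskip\noindent{\bf 3.}
The function $k_0$ has many local maxima, and our constants come partly from compactness. We do not decide whether scaling fails for kernels with a single sharp maximum on the diagonal, such as those in \cite{HNV}. Nor do we decide whether it holds for the unmodified Brownian kernel.

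\end{document}
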